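\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\newtheorem*{hyp}{Hypothesis}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}
\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}\def\vol{\operatorname{vol}}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cL{\mathcal L}\def\cP{\mathcal P}
\def\les{\lesssim}\def\ep{\epsilon}\def\vs{\varsigma}\def\vr{\varrho}

\begin{document}
\title{Compact Special Lagrangians with Prescribed Singularities in a Given Calabi--Yau Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a compact almost Calabi--Yau manifold of complex dimension $n\ge3$ with rational K\"ahler class or with $H^{2,0}=0$. Its metric is given, and may be Ricci-flat. We prove that finitely many special Lagrangian cones, placed at given points of $M$, are up to a common phase the singularities of a compact immersed special Lagrangian if and only if their links bound in a homotopy-theoretic sense. The cones need not be stable. For $n=3$ the condition always holds and the special Lagrangian can be taken embedded. For $n\ge4$ it can be taken to have only finitely many transverse double points.
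\end{abstract}

\section*{Introduction}
There are four sections. In \S\ref{soft} we produce Lagrangians with prescribed singularities and nearly constant phase; in \S\ref{glue} we join many Lagrangians by necks and perturb the result to a special Lagrangian; \S\ref{double} treats its double points; and \S\ref{ex} gives examples.

Throughout, $M$ is a compact connected complex manifold of dimension $n\ge3$, with a K\"ahler form $\omega$ and a holomorphic volume form $\Omega$.
\begin{hyp}
The class $[\omega]$ is a real linear combination of first Chern classes of holomorphic line bundles.
\end{hyp}
This holds if $[\omega]$ is rational or $H^{2,0}(M)=0$, and so for every Ricci-flat metric of holonomy $SU(n)$.

Fix distinct points $p_1,\dots,p_k\in M$, $k\ge1$. Let $C_i\subset T_{p_i}M$ be an $n$-dimensional cone, with compact smooth embedded link $\Sigma_i$, on which $\omega$ and $\Im\Omega$ vanish. Take Darboux charts $\Upsilon_i:(T_{p_i}M,0)\to(M,p_i)$ with $d\Upsilon_i|_0=\mathrm{id}$. A \emph{compact Lagrangian with cones $C_i$} is a Lagrangian immersion $\Psi:X'\to M$, where $X'$ consists of a compact part and the ends $C_i\cap\{0<|x|<c\}$, such that on these ends
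\[|\nabla^j(\Upsilon_i^{-1}\Psi(x)-x)|=O(|x|^{1+\gamma-j}),\qquad j=0,1,\]
for some $\gamma>0$. This is the immersed version of Joyce's conical singularities \cite{J}. It is \emph{special of phase $\phi$} if $\Psi^*\Im(e^{-i\phi}\Omega)=0$.

\begin{dfn}
A \emph{formal filling} of $C_1,\dots,C_k$ consists of
\begin{itemize}
\item a compact $n$-manifold $W$ with $\partial W=\bigsqcup\Sigma_i$;
\item a map $f:W\to M$ with $f(\Sigma_i)=p_i$ and $f^*[\omega]=0$ in $H^2(W,\partial W;\R)$;
\item an injective bundle map $TW\to f^*TM$ on whose image $\omega$ and $\Im\Omega$ vanish, and which over $\Sigma_i$ is the inclusion $TW=TC_i\subset T_{p_i}M$. Here the inward normal of $W$ corresponds to the radial vector of $C_i$.
\end{itemize}
\end{dfn}

\begin{thmA}
The following are equivalent.
\begin{itemize}
\item[\rm(a)] $C_1,\dots,C_k$ have a formal filling.
\item[\rm(b)] For some $\phi\in\R$, there is in $(M;\omega,\Omega)$ a compact special Lagrangian of phase $\phi$ with cones $e^{i\phi/n}C_1,\dots,e^{i\phi/n}C_k$.
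\item[\rm(c)] For a dense set of $\phi\in\R$ there is such a special Lagrangian for which $X'$ is connected, avoids the $p_i$, and is embedded except at finitely many transverse double points.
\end{itemize}
\end{thmA}

\begin{thmB}
If $n=3$ then {\rm(a)} always holds, and {\rm(c)} holds with no double points.
\end{thmB}

\begin{corC}
In the sense of {\rm(c)}, in every $M$ as above:
\begin{itemize}
\item[\rm(i)] any number of Harvey--Lawson $T^{n-1}$-cones occurs, in particular one;
\item[\rm(ii)] every cone occurs together with a single unitarily congruent copy;
\item[\rm(iii)] if $n=6$, some collection of $k$ cones unitarily congruent to the cone over $SU(3)/SO(3)$ occurs if and only if $k$ is even.
\end{itemize}
\end{corC}

The closest earlier result is that of Imagi \cite{I}. He constructs particular almost Calabi--Yau $3$-folds containing a compact special Lagrangian with one singularity, modelled on the stable $T^2$-cone of Harvey and Lawson \cite{HL}, and he raises the possibility of a Ricci-flat version. In Theorem B the manifold, the metric, the points and the cones are all given beforehand. In $\C^n$, Pacini \cite{Pa} constructs noncompact examples with several stable cones, and Dimler and Gaia \cite{DG} construct examples with boundary from arbitrary, suitably placed cones. Haskins and Pacini \cite{HP} study the topological obstructions to filling links by Lagrangians; the obstruction in (iii) is pointed out by them. Theorem A says that for immersions into $M$ there are no further obstructions.

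Stability is unnecessary here because our special Lagrangian has very many necks of Lawlor's type \cite{La}. Their sizes are free parameters, which absorb the obstructions of Joyce's deformation theory. Gluing a fixed number of such necks goes back to Butscher \cite{Bu}, Lee \cite{Le} and Joyce \cite{J}; we need estimates independent of their number. The first half of \S\ref{soft} is a Lagrangian analogue of the results of Burago and Ivanov \cite{BI} and De Rosa, Lei and Young \cite{DLY} on Gaussian images. Its matching of equidistributed pieces is in the spirit of Kahn and Markovic \cite{KM}. The second half uses a variant of Polterovich's surgery \cite{Po}.

We do not know whether the double points can be removed when $n\ge4$, and unlike \cite{I} we do not control the topology of $X'$. The phase cannot be arbitrary, since it is the argument of a period of $\Omega$. Nor can the Hypothesis simply be dropped. Take the product of an elliptic curve and a K3 surface whose K\"ahler class is orthogonal to no nonzero integral class. Cap product with $[\omega]$ is injective on its integral $H_3$, so it contains no compact special Lagrangian.

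We fix a cut-off function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Hamiltonian vector fields are defined by $X_f\lrcorner\,\omega=df$.

\section{Nearly Special Lagrangians}\label{soft}
In \S\ref{tools} we collect some tools; in \S\ref{most} we find closed Lagrangians which are nearly special on most of their volume; and in \S\ref{all} we make the phase small everywhere.

\subsection{Gradings, Spreads and Profiles}\label{tools}
There is a positive function $\psi$ on $M$ such that $\Omega|_P=\psi e^{i\theta}\vol_P$ on every oriented Lagrangian plane $P$. A \emph{graded plane} is such a pair $(P,\theta)$ with $\theta\in\R$; note that $\theta$ determines the orientation. Let $G\to M$ be the bundle of graded planes, and put $\vs(P,\theta):=(P,\theta+\pi)$. A function $F$ on $G$ is \emph{odd} if $F\circ\vs=-F$. In this section Lagrangians are immersed and graded, possibly disconnected.

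We use the Gromov--Lees theorem \cite[3.4.2]{Gr} in the following form; see also \cite{HP}. Let $f:W^n\to M$ be a Lagrangian immersion near $\partial W$, with $[f^*\omega]=0$ in $H^2(W,\partial W;\R)$. Suppose that $df$ extends from there to a Lagrangian monomorphism $TW\to f^*TM$. Then this monomorphism is homotopic, through Lagrangian monomorphisms and relative to the boundary, to the differential of a Lagrangian immersion.

A closed Lagrangian $L$ defines a measure $|L|$ on $G$, the image of its volume measure. A measure on $G$ defines in turn an $n$-current on $M$. Let $\mu_0$ be the product of $\psi\vol_M$ and the $SU(n)$-invariant probability measure on the planes with $\theta=0$. The mean of these planes is an invariant $n$-vector which kills $\Im\Omega$ and the multiples of $\omega$. So the current of $\mu_0$ is
\[T_0(\beta)=c\int_M\beta\wedge*\Re\Omega,\qquad c>0.\]
It is closed, because $*\Omega$ is a constant multiple of $\Omega$. Let $\cC(\Theta)$ be the set of weak limits of measures $t_j|L_j|$, where $t_j>0$, the $L_j$ are closed, and $\limsup_j\sup_{L_j}|\theta|\le\Theta$. This is a closed convex cone.

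\emph{Spreads.} Choose functions $h_1,\dots,h_d$ whose $2$-jets span all $2$-jets at every point of $M$. Let $\Phi_v$ be the time-one flow of $\sum v_ah_a$. It acts on $G$, commuting with $\vs$, and $v\mapsto\Phi_v\xi$ is a submersion near $0$ for every $\xi\in G$. It acts on measures, with the Jacobian along $P$ included, so that $\Phi_v|L|=|\Phi_vL|$. Let $S=S_\lambda$ be the average of these operators against a smooth probability density supported in $|v|<\lambda$. Then $S$ moves $\theta$ by $O(\lambda)$, and $S\mu\to\mu$ as $\lambda\to0$. Also $S$ has a smooth kernel. It therefore turns weak convergence, with supports in a fixed compact set, into $C^\infty$ convergence of densities.

A \emph{spread} of $L$ is $Y_N:=\bigsqcup_{i\le N}\Phi_{v_i}L$, where the $v_i$ are equidistributed for that density. Thus $N^{-1}|Y_N|\to S|L|$, and the local geometry of $Y_N$ is bounded independently of $N$.

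\emph{Magnification.} We often multiply the metric by $\ep^{-2}$, choosing first $\ep$ small and then $N$ large. The components of $Y_N$ over a ball of fixed radius are then nearly flat discs, which we call \emph{sheets}. Suppose that $tN^{-1}|Y_N|$ tends to a smooth measure $\mu_x\otimes\vol_M$, and put
\[K:=N\ep^n/t.\]
A sheet meeting $B(x,\rho)$ has volume at least $c\rho^n$ in $B(x,2\rho)$ and at most $C\rho^n$ in $B(x,\rho)$. So the number of sheets which meet $B(x,\rho)$ and have direction in a set $U$ lies between
\begin{equation}\label{count}
c\rho^n\mu_x(U^-)K-o(K)\quad\text{and}\quad C\rho^n\mu_x(U^+)K+o(K),
\end{equation}
uniformly in $x$. Here $U^-$ and $U^+$ are slightly smaller and larger than $U$, and $c,C$ depend only on $n$.

A sheet close to an affine Lagrangian plane in a Darboux chart can be \emph{flattened} onto that plane over a smaller ball, by cutting off its generating function. This changes $\theta$ only slightly.

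\emph{Profiles.} Let $(P,\theta_0)$ be a graded plane in $\C^n$ and $\zeta(t)$ an immersed curve in $\C\setminus0$. Then $(t,x)\mapsto\zeta(t)^{1/n}x$, with $x$ in the unit sphere of $P$, is a Lagrangian immersion. Its phase is $\theta_0+\arg\zeta'(t)$ modulo $\pi$. Radial parts of the curve give flat annuli.

Let $l$ be odd. A \emph{fold} is given by a curve which runs along the real axis, turns through $l\pi$ in a tiny disc about $1$, and runs back along the axis. It joins two coincident flat pieces of gradings $\theta_0$ and $\theta_0+l\pi$ along their boundary spheres. Its volume can be made arbitrarily small, and its phase kept arbitrarily near the interval between those gradings. Two copies of a flat disc, joined by a fold with $l=1$, form a closed Lagrangian which we call a \emph{doubled disc}.

\subsection{Small Phase on Most of the Volume}\label{most}
\begin{lem}\label{cancel}
Let $\mu\in\cC(\Theta)$. Let $\mu'$ be a finite positive measure supported in $|\theta|\le\Theta-\pi$ which agrees with $\mu$ on odd functions. Then $\mu'\in\cC(\Theta)$.
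\end{lem}
\begin{proof}
We first show that if $l$ is odd, $\nu\ge0$ and $\nu+\vs^l\nu\le\mu$, then $\mu-\nu-\vs^l\nu\in\cC(\Theta)$.

Fix $\eta>0$ and $\lambda\le\eta$, and take $t|L|$ very close to $\mu$. Choose finitely many disjoint balls in the unit cube of $\R^n$, with volumes $c_i$ such that $\sum c_i\ge1-\eta$. Repeat this pattern with period $\ep$ in nearly isometric charts on the simplices of a fine triangulation of $L$, and carry it to the spread $Y_N$. After shrinking the radii by a factor $1-O(\eta)$ we get disjoint round discs in $Y_N$, those of class $i$ having a common radius.

Weight the tangent plane at each centre by $t/N$ times the volume of its disc. Since $S$ is smoothing, for suitable $L$ and $\ep$ the centres of class $i$ converge, as $N\to\infty$, to a measure within $O(\eta)c_i$ of $c_iS\mu$ in total variation. Now $S\nu+\vs^lS\nu\le S\mu$. Counting in small boxes of $G$, we can therefore select disjoint pairs $(\xi,\xi')$ of these centres such that $\operatorname{dist}(\vs^l\xi,\xi')\to0$ as $N\to\infty$, and the $\xi$ are distributed as $c_iS\nu$ up to $O(\eta)c_i$.

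After magnification the two discs of a pair are arbitrarily close to one flat disc. Flatten both onto it, outside a collar of relative width $\eta$. Delete the flat parts and join what remains by a fold. The result is closed and graded, with $|\theta|\le\Theta+O(\eta)$. Its measure times $t/N$ approaches $\mu-\nu-\vs^l\nu$ as $\eta\to0$, as required.

Next, small doubled discs show that $\mu'+\vs\mu'\in\cC(\Theta)$. Write $\mu+\vs\mu'=\sum_a\vs^a\nu_a$, with each $\nu_a$ carried by $0\le\theta<\pi$. This measure kills odd functions, so the sums of the $\nu_a$ over even $a$ and over odd $a$ are the same measure $\nu$. With $f_a:=d\nu_a/d\nu$ we have
\[\mu+\vs\mu'=\sum_{a\text{ even},\ b\text{ odd}}(\vs^a+\vs^b)(f_af_b\nu).\]
By the first part we may subtract these finitely many terms from $\mu+\mu'+\vs\mu'$.
\end{proof}

\begin{lem}\label{homology}
$T_0$ is homologous to a real linear combination of closed Lagrangians.
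\end{lem}
\begin{proof}
Let $\beta$ be a closed $n$-form with zero integral on every closed Lagrangian. We must prove $T_0(\beta)=0$. Let $E\to M$ be the fibre product of the unitary frame bundle and the circle bundles of the line bundles in the Hypothesis.

By Serre's theorem on rational stable homotopy, $H_n(E;\R)$ is spanned by maps of closed stably parallelizable manifolds $L$. For the projection $f:L\to M$ of such a map, $f^*[\omega]=0$ and $f^*TM$ is trivial. The bundle $TL\otimes\C$ is stably trivial, and hence trivial for reasons of rank. So there is a unitary isomorphism $TL\otimes\C\to f^*TM$. Multiplying one coordinate by a function $L\to U(1)$, we make $\Omega$ real and positive on $TL$. By Gromov--Lees, $f$ is homotopic to a graded Lagrangian immersion. Thus $\beta$ becomes exact on $E$.

By Chevalley's theorem \cite[Chapter IX]{GHV}, the cohomology of $E$ is that of the de Rham algebra of $M$ extended by free odd generators, whose differentials are the Chern forms $c_a$ of the bundles concerned. Hence $\beta=d\beta_0+\sum c_a\wedge\beta_a$ on $M$. Each $c_a$ has type $(p,p)$ with $p>0$, so $c_a\wedge\Omega=0$. Therefore $T_0(\beta)=0$.
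\end{proof}

\begin{lem}\label{dual}
$\mu_0\in\cC(\Theta_0)$ for some $\Theta_0$.
\end{lem}
\begin{proof}
Let $\Theta_1$ exceed by $1$ both $(n+3)\pi$ and the supremum of $|\theta|$ on the Lagrangians in Lemma \ref{homology}. Let $F$ be a continuous odd function which kills $|L|$ whenever $L$ is closed with $|\theta|\le\Theta_1$. We claim that $F$ kills $\mu_0$.

Fix $x\in M$ and identify $T_xM$ with $\C^n$. For a symmetric matrix $A$, let $\hat F(A)$ be the value of $F$ on the graph of $A$, times the area element. Take a doubled disc in this graph, and add any $u\in C_c^\infty$ to the generating function of one of its sheets. Shrinking the old and the new Lagrangian to $x$, we get
\[\int\bigl(\hat F(A+\nabla^2u)-\hat F(A)\bigr)=0.\]
A continuous function with this property is an affine combination of the minors of $A$ \cite{BCO}. Graphs are dense among Lagrangian planes, so $F$ is given by a continuous primitive $n$-form $\beta$ on $M$.

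Apply $S$ to the combination in Lemma \ref{homology}. We get a smooth current which kills $\beta$, and which differs from $T_0$ by an exact primitive $n$-form $\xi$. Let $d^\Lambda$ be the commutator of $d$ with contraction by $\omega$; then $d^\Lambda\xi=0$. On a compact K\"ahler manifold an exact $d^\Lambda$-closed form is $dd^\Lambda$-exact \cite{Me}, and $dd^\Lambda$ preserves the Lefschetz decomposition \cite{TY}. So $\xi=dd^\Lambda\xi'$ with $\xi'$ primitive.

The primitive $n$-forms are an irreducible representation of the symplectic group. Hence $\xi'$ is a finite sum of terms $h\,dy_1\wedge\dots\wedge dy_n$, where $(x,y)$ is a small Darboux chart and $h$ has compact support in it. The operator $dd^\Lambda$ takes this term to the Lie derivative of $dy_1\wedge\dots\wedge dy_n$ along $\pm X_h$. Each leaf $y=\text{const}$ is one sheet of a doubled disc, so the integral of $\beta$ over it is unchanged by the flow of $h$ for short times. Integrating over $y$ gives $\int\xi\wedge\beta=0$. Thus $T_0(\beta)=0$, which is the claim.

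Now let $F$ be bounded, measurable and odd, and suppose that it kills all the $S|L|$ with $|\theta|\le\Theta_1$ on $L$. Then $S^*F$ is continuous, so $F$ kills $S\mu_0$. Apply the Hahn--Banach theorem in $L^1$. It gives a real combination of the $S|L|$ which agrees on odd functions with $S\mu_0+\nu$, where $\nu$ is supported in $0\le\theta\le\pi$ and has arbitrarily small total variation. On odd functions a minus sign can be replaced by $\vs$, so we may take the combination and $\nu$ positive. Put $\Theta_0:=\Theta_1+\pi+1$. Lemma \ref{cancel} gives $S\mu_0+\nu\in\cC(\Theta_0)$. Let $\nu\to0$, and then $\lambda\to0$.
\end{proof}

\subsection{Small Phase Everywhere}\label{all}
\begin{thm}\label{small}
Suppose that the cones have a formal filling, and let $\delta\in(0,1)$. Then $\mu_0\in\cC(\delta)$, and there is a compact Lagrangian $L_*$ with $|\theta|\le\delta$ whose ends are exactly the $\Upsilon_i(C_i)$.
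\end{thm}
\begin{proof}
Consider the same statement with the bound $\Theta$ in place of $\delta$, and with $\theta\to0$ at the $p_i$. It holds for some $\Theta=\Theta_0$, by Lemma \ref{dual} and Gromov--Lees. It suffices to pass from $\Theta\in[\delta,\Theta_0]$ to $\Theta-c$, with $c>0$ independent of $\Theta$.

Take $\lambda$ small, and then $t|L|$ very close to $\mu_0$, with $|\theta|\le\Theta+o(1)$ on $L$. The fibre measures of $tS|L|$ are uniformly close to those of $\mu_0$, and give $\{|\theta|\ge\delta/3\}$ an arbitrarily small mass $\eta$. Let $Y$ be the magnified spread of $L$, alone or together with $L_*$. Choose a maximal $1$-separated set $\{x_a\}$ in $\{\theta\ge\delta/2\}\subset Y$. We lower $\theta$ near it; the region $\theta\le-\delta/2$ is treated symmetrically. We calculate on flat sheets of constant phase, since the resulting errors tend to zero with $\ep$.

Let $U$ be the radial function on $\R^n\setminus0$ which vanishes for $r\ge4$ and satisfies $\Delta U=-\chi(r/2)r^{-3}$. Then $U'>0$ for $r\le2$. Put
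\[u(x):=\sum_aU(x-x_a)\prod_{a'\ne a}\bigl(1-\chi(|x-x_{a'}|/r_0)\bigr).\]
Where $r_0\le|x-x_a|\le2r_0$ we have $\Delta u\le-(2r_0)^{-3}+Cr_0^{-2}$. Fix $r_0$ so small that this is at most $-1$. Then $\Delta u\le-1$ within distance $1$ of the $x_a$, and $u$ is radial within distance $r_0$.

Outside the balls $B(x_a,r_0/2)$, replace $Y$ by the graph of $b\,du$, with $b>0$ small. The phase changes by $b\Delta u+O(b^3)$. It therefore drops by at least $b/2$ on $\{\theta\ge\delta/2\}$, and changes by $O(b)$ everywhere.

Near $x_a$, where the old phase is $\theta_a$, this graph has the profile $\zeta=(r+ibU'(r))^n$. Follow it inwards. At $r=r_0/2$ it has $0<\Im\zeta=O(b)$, and travels in the direction $\pi-b'$, where $b/2\le b'=O(b)$. Continue it as follows.
\begin{itemize}
\item Go straight on to the ray $\arg\zeta=\pi-\delta/8$, which is met at $|\zeta|=O(b/\delta)$.
\item Turn clockwise so as to move radially outwards.
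\item Follow a spiral $\zeta=e^{y+i\vartheta(y)}$, with $-\delta/8\le\vartheta'\le0$, until $\vartheta=\pi-\theta_a$. Then go on radially.
\end{itemize}
We round off the corners. The phase is $\theta_a-\pi$ plus the direction of travel. So it stays in $[-\delta/8,\theta_a-b/2]$ and ends at $0$. The spiral multiplies $|\zeta|$ by at most $e^{C\Theta_0/\delta}$. We can therefore fix $b=b(\delta,\Theta_0)$ so that it ends within distance $1/4$ of $x_a$. Beyond that the new piece lies in the plane $P_a:=e^{i(\pi-\theta_a)/n}T_{x_a}Y$, graded by $0$.

We now need a sheet of the spread which can be flattened onto $(P_a,0)$ over $B(x_a,1)$ while keeping $|\theta|\le\delta/8$. By \eqref{count} there are at least $c(\delta)K$ such sheets. On the other hand, at most $C\eta K+o(K)$ of the points $x_{a'}$ lie within distance $20$ of $x_a$ in $M$. So we can choose the sheets one after another, with disjoint flattening regions. Remove from each the disc of radius $1/2$ about $x_a$, and attach the new piece there.

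The result is graded, with $|\theta|\le\max(\Theta-b/4,3\delta/4)$. Each $x_a$ affects a bounded volume, so the normalized measure changes by $O(\eta)$. The construction without $L_*$ proves the first assertion for the lower bound, on letting $\eta,\lambda\to0$. The construction with $L_*$ proves the second.
\end{proof}

On a plane with $\theta=0$ we have $X_f\lrcorner\,\Im\Omega=-\psi*df$. The mean of the orthogonal projections onto such planes is half the identity. Hence
\begin{equation}\label{elliptic}
T_0(dH\wedge X_f\lrcorner\,\Im\Omega)=-\tfrac12\int_M\psi^2\langle dH,df\rangle.
\end{equation}

\begin{lem}\label{balance}
There are measures $\mu^j=\Phi^jS_{\lambda_j}(t_j|L_j|)$, with $L_j$ closed and $\Phi^j$ a symplectomorphism, and numbers $\phi_j\to0$, such that:
\begin{itemize}
\item[\rm(a)] $\sup|\theta|\to0$ on their supports, and their fibre measures tend weakly to those of $\mu_0$, uniformly over $M$;
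\item[\rm(b)] their currents $T^j$ tend to $T_0$ in $C^\infty$;
\item[\rm(c)] $T^j(f\Im(e^{-i\phi_j}\Omega))=0$ for every function $f$.
\end{itemize}
\end{lem}
\begin{proof}
Theorem \ref{small} and a diagonal argument give (a) and (b) with $\Phi^j=\mathrm{id}$. For a small function $H$, take the graph of $dH$ in a Weinstein neighbourhood of the diagonal of $M\times M$. Its projections $a_H,b_H:M\to M$ define a symplectomorphism $b_Ha_H^{-1}$. With $T^j$ regarded as a form, (c) becomes
\[a_H^*T^j\wedge b_H^*\Im(e^{-i\phi}\Omega)=0.\]
For $T_0$ this holds at $(H,\phi)=0$. By \eqref{elliptic}, the linearization there is a nonzero multiple of $d^*(\psi^2dH)$ plus a nonzero multiple of $\psi^2\phi$. On H\"older spaces, with $\int H=0$, this is an isomorphism. The implicit function theorem and elliptic regularity give solutions which tend to zero in $C^\infty$.
\end{proof}

\section{Gluing Construction}\label{glue}
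We suppose that the cones have a formal filling. In \S\ref{blocks} we choose the positions of the necks; in \S\ref{approx} we insert them; and in \S\ref{perturb} we solve the equation.

The parameters $s,R,R_*,\tau,j,\ep,N$ are fixed in this order. Each is as small ($s,\tau,\ep$) or as large ($R,R_*,j,N$) as the earlier ones require. Constants $c,C_0$ depend only on $M$ and the cones. Those hidden in $\les$ may also depend on $s$. By $o(1)$ we mean a quantity which, for fixed $s,R,R_*$, can be made arbitrarily small by the choice of the other four parameters.

\subsection{Building Blocks}\label{blocks}
Let $X_0$ be the disjoint union of the spread of $L_j$, moved by $\Phi^j$, and a Lagrangian $L_*$ with $|\theta|\le1/j$ from Theorem \ref{small}. Put $\phi:=\arg\int_{X_0}\Omega$; then $\phi\to\phi_j$ as $N\to\infty$. Rotate the ends of $L_*$ by $e^{i\phi/n}$, using Hamiltonians supported in the charts $\Upsilon_i$.

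From now on we replace $\theta$ by $\theta-\phi$ and magnify by $\ep^{-1}$, scaling $\Omega$ so that $\psi$ is unchanged. Put $\Xi:=\Im(e^{-i\phi}\Omega)$. Then
\[\int_{X_0}\Xi=0,\qquad|\theta|\le\delta\ \text{ on }X_0,\]
where $\delta\to0$ as $j\to\infty$. As $N\to\infty$, the currents $K^{-1}X_0$ tend to the magnification $T$ of $T^j$.

Let $\vr$ be the distance to the vertex on the conical ends, and $\infty$ elsewhere. On the ends $\theta=O(\ep\vr)$. Where $\vr\ge R_*/4$, the second fundamental form of $X_0$ and its derivatives are $O(1/R_*)$.

A \emph{Lawlor pair} is an $SU(n)$-image of an ordered pair $(\R^n,\operatorname{diag}(e^{ia_l})\R^n)$ with $a_l>0$ and $\sum a_l=\pi$. It has a \emph{Lawlor neck} $\Lambda\cong\R\times S^{n-1}$, an embedded special Lagrangian depending smoothly on the angles \cite{La,J}. The ends of $\Lambda$ are graphs over the two planes, with generating functions whose $i$-th derivatives are $O(|x|^{2-n-i})$. Its waist bounds a solid ellipsoid in $\operatorname{diag}(e^{ia_l/2})\R^n$, on which $\Im dz_1\wedge\dots\wedge dz_n$ is the volume form.

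Take a maximal $\frac12$-separated set $\{z\}$ in $M$, and a partition of unity $\chi_z$ with supports in $B(z,1)$ and bounded derivatives. For a constant $D$ fixed below, let $V_z$ be the set of sheets of $X_0$ over $B(z,D)$ which meet $B(z,2)$ and on which $\vr>R_*/2$. By \eqref{count}, $cK\le\#V_z\le C_0K$.

Choose on $V_z$ an expander graph \cite{HLW}. That is, the degrees are at most $C_0$, and at least $c\#U$ edges leave any set $U$ of at most half the vertices. The max-flow min-cut theorem gives:
\begin{equation}\label{flow}
\parbox{0.85\textwidth}{every function $Q$ on $V_z$ with sum zero is the divergence of a flow along the edges which is bounded by $C_0\max|Q|$.}
\end{equation}

\begin{lem}\label{network}
There are constants $q,D,\sigma$, depending only on $M$, such that we can assign to every edge $\{A,B\}$ of every $V_z$ a loop of distinct sheets
\[A=A_0,\ A_1,\ \dots,\ A_q=B,\ \dots,\ A_{2q}=A\]
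in $V_z$, with the following properties.
\begin{itemize}
\item[\rm(a)] $A_i$ and $A_{i+1}$ meet at a point of $B(z,D/2)$, which we call a \emph{site}. There their tangent planes are within $O(\delta)$ of a Lawlor pair with $|a_l-\pi/n|\le2/n$.
\item[\rm(b)] Call the two corresponding points of $X_0$ the \emph{feet} of the site. Then all feet of all loops are at mutual distance at least $10\sigma$ in $X_0$.
\end{itemize}
\end{lem}
\begin{proof}
Consider the $g\in SU(n)$ for which $(\R^n,g\R^n)$ is a Lawlor pair with $|a_l-\pi/n|<1/n$. They form a nonempty open set. It contains an element of finite order, so some power of it is a neighbourhood of $1$. Hence its $q$-th power is all of $SU(n)$ for some $q\ge3$. Any two special planes thus lie opposite each other on a loop of $2q$ such pairs.

By \eqref{count} and Lemma \ref{balance}(a), at least $cK$ sheets of $V_z$ have direction near any given special plane. Uniformly transverse sheets meeting $B(z,2)$ intersect at a bounded distance from $z$; this fixes $D$. So each edge has at least $cK^{2q-2}$ sequences satisfying (a). Choose one of them uniformly at random, independently for each edge.

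Two given sheets of $V_z$ are consecutive in a given loop with probability $O(K^{-2})$. The exceptions are the boundedly many edges with one of them as an endpoint, for which the probability is $O(K^{-1})$. So the expected number of loops of $V_z$ in which they are consecutive is $O(K^{-1})$. Also $O(\sigma^nK)$ sheets pass within $10\sigma$ of a given point. Hence the expected number of feet within $10\sigma$ of a given point of $X_0$ is $O(\sigma^n)$.

A single loop repeats a sheet with probability $O(K^{-1})$. Its two feet on $A_i$ are within $10\sigma$ with probability $O(\sigma^n)$, because at least one neighbour of $A_i$ is not prescribed.

Each way of failing thus involves one or two edges, and the probabilities of those involving a given edge add up to $O(\sigma^n+K^{-1})$. For small $\sigma$ this is less than $1/8$. The Lov\'asz local lemma \cite[Lemma 5.1.1]{AS} then gives a choice with no failure.
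\end{proof}

\subsection{Construction of an Approximate Solution}\label{approx}
At each site take a Darboux chart in which the two sheets are exactly a Lawlor pair. We can arrange that the metric and $\Xi$ differ from the Euclidean metric and from $\psi(\text{site})\Im dz_1\wedge\dots\wedge dz_n$ by $O(\delta+|x|/R_*)$, with derivatives $O(1/R_*)$. Scale $\Lambda$ so that its ellipsoid has volume $1/\psi(\text{site})$. Replace the two planes by $\tau\Lambda$, cutting off its generating functions between $|x|=\sigma/2$ and $|x|=\sigma$. We call the new piece in $|x|\le\sigma$ a \emph{junction}.

This gives a Lagrangian $Z$ homologous to $X_0$. It is connected, because each expander is connected and neighbouring $V_z$ have sheets in common.

Define weights on $Z$ by
\[\begin{array}{llll}
r=|x|,&w=r^{\frac12-n}+\tau^{\frac12}r^{-\frac12-n},&v=r^{-n}+\tau^{-\frac18}r^{\frac12-n}&\text{on junctions},\\[2pt]
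r=\min(1,\vr),&w=\min(1,\vr/R_*)^\gamma,&v=\tau^{-\frac18}w&\text{elsewhere}.
\end{array}\]
The two definitions are comparable where they meet. Here $\gamma\in(0,1)$ is chosen so that no $C_i$ carries a nonzero homogeneous harmonic function of degree $2+\gamma$. Since $r\ge c\tau$ on junctions, we have, for any unit ball $B\subset M$,
\begin{equation}\label{weights}
v\les\tau^{-n},\qquad v^2\les\tau^{-n}w,\qquad\int_{Z\cap B}w\le C_0K,\qquad\int_{Z\cap B}rv\les\tau^{-\frac18}K.
\end{equation}

Let $|\cdot|_i$ denote the $C^{i,1/2}$ norm on the ball of radius $cr$ about a point, with each derivative and H\"older quotient multiplied by the corresponding power of $r$. On $X_0$ we use the same notation with $r=\min(1,\vr)$. For $n$-forms $e$ and closed $1$-forms $\beta$ on $Z$ put
\[\|e\|:=\sup|e|_0/w,\qquad\|\beta\|:=\sup|\beta|_1/(rv).\]
We identify functions with $n$-forms when convenient.

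The geometry of $Z$ is uniformly bounded at the scale $r$. So the normal exponential map and Moser's argument give an immersed Weinstein neighbourhood of width $cr$, with uniform bounds at that scale and with fibres normal to $Z$. A closed $\alpha$ with $\|\alpha\|\le c\tau^n$ defines a Lagrangian immersion $\Psi_\alpha$ with the same cones as $Z$; we consider only such $\alpha$. We have to solve
\[\cP(\alpha):=\Psi_\alpha^*\Xi=0.\]
Let $\cL_\alpha$ be the derivative of $\cP$ at $\alpha$, so that $\cL_0\beta=d(\psi\cos\theta*\beta)$. Both $\cP(\alpha)$ and $\cL_\alpha\beta$ have integral zero. Pointwise, $\cP$ is a uniformly smooth function of $(\alpha/r,\nabla\alpha)$. So \eqref{weights} gives
\begin{equation}\label{quad}
\|(\cL_\alpha-\cL_{\alpha'})\beta\|\les\tau^{-n}\|\alpha-\alpha'\|\|\beta\|.
\end{equation}

We need a second norm, which measures the cancellation between the errors on different sheets. For a function $f$ on $M$ put
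\[f^\sharp(x):=\sup_{B(x,1)}(|\nabla^2f|+\ep|\nabla f|),\qquad\eta_f:=X_f\lrcorner\,\Xi.\]
Then $|d\eta_f|\les f^\sharp$. For a linear functional $\nu$ on functions put
\[[\nu]:=\sup\Bigl\{|\nu(f)|:\int_Mf^\sharp\le1\Bigr\}.\]
For fixed $\ep$ these $f$ are bounded in $C^2$ modulo constants. Weak convergence as $N\to\infty$ is therefore uniform over them. Define
\[(\nu_\alpha e)(f):=K^{-1}\int_Z(f\circ\Psi_\alpha)\,e,\qquad(\cB_\alpha\beta)(f):=K^{-1}\int_Z\beta\wedge\Psi_\alpha^*\eta_f.\]
From $\omega\wedge\Xi=0$ we get $d(f\Xi)=-\omega\wedge\eta_f$. Cartan's formula then gives the conservation law
\begin{equation}\label{law}
\frac d{dt}\,\nu_{\alpha+t\beta}\cP(\alpha+t\beta)=\cB_{\alpha+t\beta}\beta.
\end{equation}
The same holds for any family of Lagrangian immersions, with $\beta$ its closed variation form.

Since $\beta$ is closed, exact terms in $\Psi_\alpha^*\eta_f$ do not contribute to $\cB_\alpha\beta$. We use this in two ways. First, let $\Psi,\Psi'$ be joined by a homotopy with bounded differentials, whose tracks have length at most $\ell\le1$. The homotopy formula gives
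\begin{equation}\label{homotopy}
\Bigl|\int\beta\wedge(\Psi^*-\Psi'^*)\eta_f\Bigr|\les\int|\beta|\,\ell f^\sharp.
\end{equation}
With \eqref{weights} this implies
\begin{equation}\label{wquad}
[(\cB_\alpha-\cB_{\alpha'})\beta]\les\tau^{-n}\|\alpha-\alpha'\|\|\beta\|.
\end{equation}
Second, by the Poincar\'e lemma $\eta_f$ is exact up to $O(f^\sharp)$ on a small ball. So if $\beta$ has compact support in the junctions $J$, then
\begin{equation}\label{wjunction}
[\cB_\alpha\beta]\les\sup_J\|\beta\|_{L^1(J)}.
\end{equation}

We now prove three local lemmas. The first carries functions from $X_0$ to $Z$. For a function $u$ on $X_0$ put $\|u\|_*:=\sup|du|_1/r^{1+\gamma}$. Near each foot replace $u$ by $u-\chi(|x|/\tau^{1/2})(u-u(\text{foot}))$. The differential of the result defines a closed form $\tilde du$ on $Z$. Similarly, multiplication by $1-\chi(|x|/\tau^{1/2})$ turns an $n$-form $g$ on $X_0$ into an $n$-form $\tilde g$ on $Z$. Put $(\cB u)(f):=K^{-1}\int_{X_0}du\wedge\eta_f$.

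\begin{lem}\label{transplant}
$\|\tilde du\|+\|\cL_\alpha\tilde du-\widetilde{\psi\Delta u}\|+[\cB_\alpha\tilde du-\cB u]=o(1)\|u\|_*$.
\end{lem}
\begin{proof}
Let $\|u\|_*=1$. The first term is at most $C(R_*)\tau^{1/8}$. By \eqref{quad} we may take $\alpha=0$ in the second. The cut-off costs $O(1/r)$ at $r\approx\tau^{1/2}$. The difference between $Z$ and $X_0$ costs $O(\tau^nr^{-n-1})$ for $r\ge\tau^{1/2}$. Both are $o(w)$, and so are the errors due to $\theta$ and $d\psi$. For the third term apply \eqref{homotopy} on the support of $\tilde du$, with $\ell\les\tau^nrv$, and use \eqref{weights}. The change made in $u$ is $O(\tau^{1/2})$, and contributes $o(1)$ after an integration by parts.
\end{proof}

Call an $n$-form on $X_0$ \emph{neutral of size $a$} if it is a sum of pieces $g_i$ as follows. Each $g_i$ is supported in a disc of radius $O(1)$ in $\{\vr\ge R_*/2\}$, and has $\int g_i=0$ and $|g_i|_0\les a$. A unit ball of $X_0$ meets $O(1)$ of these discs.

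\begin{lem}\label{sheet}
If $g$ is neutral of size $a$, there is $u$ supported in $\vr\ge R_*/4$ with
\[|\psi\Delta u-g|_0\les a/R,\qquad\|u\|_*\le C(R)a,\qquad[\cB u]\les Ra.\]
\end{lem}
\begin{proof}
Let $\Gamma$ be the fundamental solution on $\R^n$, and $\rho_R$ a radial bump of mass $1$ and radius $R$. By the mean value property $\Gamma_R:=\Gamma-\Gamma*\rho_R$ is supported in $|x|\le R$. In a nearly Euclidean chart about $g_i$, put $u_i:=\Gamma_R*g_i$ divided by the value of $\psi$ at the centre.

The Euclidean Laplacian of $\Gamma_R*g_i$ is $g_i-\rho_R*g_i$. Since $\int g_i=0$,
\[|\rho_R*g_i|_0\les aR^{-n-1},\qquad|u_i|\les a(1+|x|)^{1-n}.\]
At any point $O(R^n)$ of the $u_i$ are nonzero. So $u:=\sum u_i$ has $|u|\les Ra$ and leaves an error $O(a/R)$. The curvature adds $C(R)a/R_*$, which is smaller. Finally $\cB u(f)=-K^{-1}\int u\,d\eta_f$.
\end{proof}

Identify each junction $J$ with a part of $\tau\Lambda$. Let $\cL_J$ be $\psi(\text{site})\,d*$ for the Euclidean metric of $\tau\Lambda$. A \emph{junction form} is a closed form $\beta$, compactly supported in the junctions, with $|\beta|_1\les r^{1-n}$.

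\begin{lem}\label{junction}
{\rm(a)} If $|e|_0\le w$ on $J$, there is a junction form $\beta$ on $J$ such that $e+\cL_J\beta$ vanishes for $r\le\sigma/8$ and $|e+\cL_J\beta|_0\les1$.

{\rm(b)} There is a junction form $\beta$ on $J$ such that $\cL_J\beta$ vanishes for $r\le\sigma/8$ and has integrals $1$ and $-1$ on the two ends.

{\rm(c)} Every junction form satisfies $\|\beta\|+[\cB_\alpha\beta]\les1$ and
\[\|\cL_\alpha\beta-\cL_J\beta\|\les R_*^{-1}+\tau^{-n}\|\alpha\|+o(1).\]
\end{lem}
\begin{proof}
Since $\tau\Lambda$ is minimal, $|x-y|^{2-n}$ is superharmonic on it. Its Green function is therefore $O(|x-y|^{2-n})$. We have $\int_Jw\les1$ and $w\les r^{-n}$. So the decaying solution of $\cL_Jdu=-\chi(8r/\sigma)e$ satisfies $|u|\les r^{2-n}$, and $|du|_1\les r^{1-n}$ by Schauder's estimate. Then $\beta:=d(\chi(4r/\sigma)u)$ proves (a).

Take a function on $\Lambda$ equal to $0$ and $1$ far out on the two ends, and correct it to a harmonic function by a Green potential. It is constant up to $O(r^{2-n})$ on each end. Its flux through the waist equals its Dirichlet energy, which is nonzero. Rescale it to $\tau\Lambda$, normalize the flux, and cut off the nonconstant part on each end. Its differential proves (b).

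At the scale $r$, the coefficients of $\cL_0$ and $\cL_J$ differ by $O(\delta+r/R_*+\tau^n)$. With \eqref{quad} and \eqref{wjunction} this gives (c).
\end{proof}

We measure errors by
\[m_\alpha(e):=\|e\|+R^{-2}[\nu_\alpha e],\qquad m(\alpha):=m_\alpha(\cP(\alpha)).\]

\begin{lem}\label{initial}
There is a closed $\alpha_0$ with $\|\alpha_0\|=o(1)\tau^n$ and $m(\alpha_0)\les\tau^n/R$.
\end{lem}
\begin{proof}
In the Euclidean model, cutting off a neck produces an error of size $O(\tau^n)$ on each of two annuli. By Stokes' theorem their integrals are $\pm\tau^n$, which is the integral over the ellipsoid. The sign depends only on whether the annulus lies on the first or the second plane of the pair. Each sheet of a loop occurs once in each role. So these errors form a neutral $g$ of size $\tau^n$.

The rest of $\cP(0)$ is $O(\delta+\tau^nr^{1-n}/R_*)$ on junctions, $O(\ep\vr)$ near the vertices, and $O(\delta)$ elsewhere. Its norm is $\les\tau^n/R_*$.

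The functional $f\mapsto K^{-1}\int_{X_0}f\Xi$ kills constants, and tends to zero as $N\to\infty$ by Lemma \ref{balance}(c). Now let the size $\tau'$ of the necks grow from $0$ to $\tau$. The variation form is supported in the junctions and is $O(\tau'^{\,n-1}r^{1-n})$. So \eqref{law} and \eqref{wjunction} give $[\nu_0\cP(0)]\les\tau^n$.

Take $u$ from Lemma \ref{sheet}, and put $\alpha_0:=-\tilde du$. The conclusion follows from Lemma \ref{transplant}, \eqref{quad} and \eqref{law}.
\end{proof}

\subsection{Perturbation to the True Solution}\label{perturb}
\begin{thm}\label{step}
Suppose $\|\alpha\|\le\tau^nR^{-1/2}$ and $\|\cP(\alpha)\|\le\tau^n$. Let $\int_Ze=0$ and $m:=m_\alpha(e)$. Then there is a closed $\beta$ with
\[\|\beta\|\les m\log R,\qquad\|e+\cL_\alpha\beta\|+R^{-2}[\nu_\alpha e+\cB_\alpha\beta]\le m/4.\]
\end{thm}
\begin{proof}
We remove the average of $e$ over the sheets by a function on $M$. We then pass the rest from sheet to sheet through the necks, until it is neutral.

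\emph{Step 1: the average.} Let $I_sf(x)$ be the mean of $f\circ\exp_x$ against a radial bump of radius $s$. Then $|I_sf-f|\le s^2f^\sharp$. The functional $f\mapsto\nu_\alpha e(I_sf)$ has a smooth density $g$ on $M$, with
\[\int_Mg=0,\qquad\|g\|_{C^2}\les\|e\|,\qquad[\nu_\alpha e-g]\le C_0s^2\|e\|,\qquad[g]\les R^2m.\]
Solve $T(dH\wedge\eta_f)=-\int gf$ for all $f$. By \eqref{elliptic} and Lemma \ref{balance}(b), this is a uniformly elliptic equation in divergence form, whose coefficients are uniformly smooth before magnification. Its Green function therefore satisfies $|\nabla_x^i\nabla_y^{i'}\mathcal G|\les d^{\,2-2n-i-i'}$, where $d=d(x,y)\les1/\ep$.

To estimate $\nabla^iH(x)$ for $i=1,2,3$, split $g$ by cut-offs at distances $1$ and $R$ from $x$. The inner part contributes $O(m)$, by Schauder's estimate. The middle part contributes $O(m\int_1^{2R}t^{1-i}dt)$. The outer part is the pairing of $g$ with $f=(1-\chi(d/R))\nabla_x^i\mathcal G(x,\cdot)$. This has $\int f^\sharp\les R^{-i}$, so it contributes $O(R^{2-i}m)$. Thus
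\[|\nabla H|\les Rm,\qquad|\nabla^2H|+|\nabla^3H|\les m\log R.\]

Let $u$ be $H|_{X_0}$, replaced on the ends by $H-\chi(\vr/R_*)(H-H(p_i))$. Then $|\Delta u|_0\les m\log R$. Also $[\cB u+g]=o(1)m$ on taking $N$ large. Put $\beta_1:=\tilde du$ and $e_1:=e+\cL_\alpha\beta_1$. Lemma \ref{transplant} gives
\begin{equation}\label{one}
\|e_1\|\les m\log R,\qquad[\nu_\alpha e+\cB_\alpha\beta_1]\le(C_0s^2+o(1))m.
\end{equation}
By \eqref{law}, $\cB_\alpha\beta_1(f)$ and $\nu_\alpha\cL_\alpha\beta_1(f)$ differ by $O(K^{-1}\int|df||\beta_1||\cP(\alpha)|)$. For $f=\chi_z$ this is $o(1)m$. So the forms $e_z:=(\chi_z\circ\Psi_\alpha)e_1$ satisfy
\begin{equation}\label{cell}
\Bigl|\int e_z\Bigr|\le(C_0s^2+o(1))mK.
\end{equation}

\emph{Step 2: the necks.} Apply Lemma \ref{junction}(a) to each $e_z$ on each junction which meets its support. Up to the errors in Lemma \ref{junction}(c), this replaces $e_z$ by $\tilde g_z$, where $g_z$ is a form on $X_0$ supported over $B(z,2)$. It has the same integral as $e_z$, and
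\[|g_z|_0\les m\log R\cdot\min(1,\vr/R_*)^\gamma.\]

\emph{Step 3: the vertices.} By the choice of $\gamma$, whenever $|h|\le\vr^\gamma$ on $C_i\setminus0$ there is $u$ with $\Delta u=h$ and $|u|+\vr|du|\les\vr^{2+\gamma}$. This is the invertibility of the Laplacian of a complete cone at a nonexceptional weight \cite{LM}. The pointwise form follows by splitting $h$ dyadically and using two neighbouring weights.

Apply it to $h:=\chi(\vr/R_*)\sum g_z$, and multiply the solution by $\chi(\vr/2R_*)/\psi(p_i)$. We get $u$ with $\|u\|_*\le C(R,R_*)m$ and $\psi\Delta u=h-h'$, up to an error of norm $o(1)m$. Here $h'$ is supported in $2R_*\le\vr\le4R_*$. By scale invariance $|h'|_0\les m\log R$, with a constant independent of $R_*$.

Add $-\tilde du$ to our form, and accordingly replace $g_z$ by $(1-\chi(\vr/R_*))g_z+\chi_zh'$. Now $g_z$ is supported on the sheets of $V_z$. This step affects a volume independent of $N$. So $[\cB u]=o(1)m$, and \eqref{cell} still holds for $g_z$.

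\emph{Step 4: the exchange.} For $A\in V_z$ put $Q(A):=\int_Ag_z$, so that $|Q|\les m\log R$. By \eqref{cell} its mean satisfies $|\bar Q|\le(C_0s^2+o(1))m$. Subtract from $g_z$ a bump of mass $\bar Q$ on each sheet. These bumps, summed over all $z$, are left as an error of norm at most $(C_0s^2+o(1))m$.

By \eqref{flow}, $Q-\bar Q$ is the divergence of a flow of size $\les m\log R$. Send the amount assigned to the edge $\{A,B\}$ through the junctions between $A_0,\dots,A_q$, using Lemma \ref{junction}(b). After this the contribution of $z$ has integral zero on every sheet of $V_z$. The total is thus neutral of size $m\log R$. Remove it by Lemmas \ref{sheet} and \ref{transplant}.

\emph{Conclusion.} Let $\beta$ be the sum of all the forms used. It is $m\log R$ times a junction form, plus forms of norm $o(1)m$. Hence $\|\beta\|\les m\log R$. Collecting the errors, the quantity to be estimated is at most
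\[\bigl(C_0s^2+C(s)(R^{-1}+R_*^{-1}+R^{-1/2})\log R+o(1)\bigr)m.\]
Our order of choosing the parameters makes this at most $m/4$.
\end{proof}

\begin{thm}\label{exist}
There is a closed $\alpha$ with $\|\alpha\|\les\tau^n(\log R)/R$ and $\cP(\alpha)=0$.
\end{thm}
\begin{proof}
Start from $\alpha_0$. Given $\alpha_i$, take $\beta_i$ from Theorem \ref{step} with $e=\cP(\alpha_i)$, and put $\alpha_{i+1}:=\alpha_i+\beta_i$. By \eqref{quad}, \eqref{law} and \eqref{wquad},
\[m(\alpha_{i+1})\le\tfrac14m(\alpha_i)+C(s)\tau^{-n}(\log R)^2m(\alpha_i)^2.\]
Since $m(\alpha_0)\les\tau^n/R$, induction gives $m(\alpha_i)\le2^{-i}m(\alpha_0)$ and $\|\alpha_i\|\les\tau^n(\log R)/R$. In particular the hypotheses of Theorem \ref{step} persist. The $\alpha_i$ converge to a solution.
\end{proof}

By elliptic regularity $\Psi_\alpha$ is smooth. Near the vertices $|\alpha|_1=O(\vr^{1+\gamma})$. So $\Psi_\alpha$ is a connected compact special Lagrangian of phase $\phi$ with cones $e^{i\phi/n}C_i$, and $\phi$ is as small as we wish.

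\section{Double Points}\label{double}
In \S\ref{transverse} we make the self-intersections transverse, and in \S\ref{three} we remove them when $n=3$.

\subsection{Transversality}\label{transverse}
Let $\alpha$ be the solution just found, or any nearby solution. Then $\cB_\alpha=\nu_\alpha\cL_\alpha$ by \eqref{law}. Iterating Theorem \ref{step}, we find:
\begin{equation}\label{onto}
\text{if }\textstyle\int e=0\text{ then }e=\cL_\alpha\beta\text{ with }\beta\text{ closed and }\|\beta\|\les m_\alpha(e)\log R.
\end{equation}
Here $\cL_\alpha\beta=d(\psi*\beta)$ for the metric induced by $\Psi_\alpha$. Integration by parts shows that its kernel injects into $H^1(Z;\R)$. So the solutions near $\alpha$ form a finite-dimensional manifold $\mathcal M$, with tangent space $\ker\cL_\alpha$.

\begin{lem}\label{move}
Let $x_1,\dots,x_l\in Z$, $l\le3$, be distinct points with the same image under $\Psi_\alpha$. For every $i$, with at most one exception, there are elements of $\ker\cL_\alpha$ whose values at $x_i$ form a uniformly bounded and nondegenerate basis, and whose values at the other points are $o(1)$. There is no exception if the image is one of $p_1,\dots,p_k$.
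\end{lem}
\begin{proof}
Put $R':=\tau^{-n}$ and $r_1:=\tau^{n/(n+1)}$. Let $A\subset X_0$ be a disc of radius $2R'$ on which $\vr\ge R'^3$. Put $u:=\chi(|x|/R')\ell(x)$ on $A$, where $\ell$ is linear with $|d\ell|\le1$, and $u:=0$ elsewhere. Then $|du|_1\les1$ and $|\Delta u|_0\les\tau^n$.

In the chart at a site, let $\ell_J$ be the linear function whose differential agrees with $du$ at both feet. Define a closed form $\beta$ on $Z$ as $\Psi_\alpha^*d\ell_J$ on the part $r\le r_1$ of each junction, and as $du$ outside the parts $r\le2r_1$. In between we interpolate the primitives. Up to a constant they differ by $O(r_1^2+\tau^nr_1^{1-n})=O(r_1^2)$.

For a function $f$ on $M$ we have $\cL_\alpha\Psi_\alpha^*df=-\Psi_\alpha^*d\eta_f$. Hence $|\cL_\alpha\beta|_0\les1$ on the parts $r\le2r_1$. Elsewhere $|\cL_\alpha\beta|_0\les\tau^nv/r$, and $\beta$ vanishes near the vertices. Dividing by $w$ gives
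\[\|\cL_\alpha\beta\|\les\tau^{n-1+1/(2n+2)}.\]
The support of $\beta$ has volume independent of $N$, so $m_\alpha(\cL_\alpha\beta)$ obeys the same bound. Now use \eqref{onto} and $rv\les\tau^{1-n}$. They give an element of $\ker\cL_\alpha$ which is uniformly within $o(1)$ of $\beta$.

Associate to $x\in Z$ the two feet of its junction if it lies in a part $r\le2r_1$, and its projection to $X_0$ otherwise. Take $A$ centred at the associated points. As $\ell$ varies, the values $\beta(x)$ span $T_x^*Z$ uniformly; for $r\le r_1$ this is because the $\ell_J$ span all linear functions. Moreover $\beta$ vanishes at every point which has no associated point on $A$.

A nearly flat disc, together with the junctions which have a foot on it, is embedded by $\Psi_\alpha$. The same holds for a conical region $\vr\le2R'^3$, which also avoids the $p_i$. So two different $x_i$ cannot have associated points on the same $A$, and at most one $x_i$ has an associated point in such a conical region. That one is the exception.
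\end{proof}

\begin{proof}[Proof of Theorem {\rm A}]
Suppose (a). The value $\beta(x)$ determines the normal component of the variation of $\Psi_\alpha$ at $x$. So by Lemma \ref{move} the evaluation maps of $\mathcal M$ on pairs and on triples of distinct points are transverse to the diagonals of $M^2$ and $M^3$. The evaluation map on single points is transverse to the $p_i$. By Sard's theorem a generic member of $\mathcal M$ has only transverse double points and avoids the $p_i$. Its ends are embedded, so the double points are finite in number.

This gives (c) with $\phi$ arbitrarily near $0$. For any $\phi_0$, multiplication by $e^{i\phi_0/n}$ identifies the formal fillings of the $C_i$ with those of the $e^{i\phi_0/n}C_i$ relative to $e^{-i\phi_0}\Omega$. So we get a dense set of phases.

Clearly (c) implies (b). Given (b), let $W$ be $X'$ with a copy of $\Sigma_i$ added at each end. The immersion extends to $W$, and pulls $\omega$ back to zero. Its tangent map, written in the conical frames, extends too. After multiplication by $e^{-i\phi/n}$ this is a formal filling.
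\end{proof}

\subsection{Removal in Dimension Three}\label{three}
\begin{thm}\label{embedded}
If $n=3$ and the cones have a formal filling, then {\rm(c)} holds with no double points.
\end{thm}
\begin{proof}
Fix a generic member $X$ of $\mathcal M$. We keep only $X$ and the surjectivity \eqref{onto}, and reuse the letters $\sigma,\tau$ for new small parameters. At a double point the three angles between the sheets add up to $\pi$ or $2\pi$. Exchanging the sheets replaces $a_l$ by $\pi-a_l$, so they form a Lawlor pair in one order.

Insert at every double point a junction of radius $\sigma$ with neck $\tau\Lambda$. The result is embedded. Define norms as before, but with $v=w=r^{-5/2}$ on the new junctions, $v=w=r^\gamma$ near the vertices, and both comparable to $1$ elsewhere. The calculation in Lemma \ref{initial} gives $\|\cP(0)\|\le C(\sigma)\tau^3$. Estimate \eqref{quad} holds with $\tau^{-5/2}$ in place of $\tau^{-3}$.

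Let $\int e=0$ and $\|e\|=1$. On $\tau\Lambda$ the Green potential of $r^{-5/2}$ is $O(r^{-1/2})$. So the proof of Lemma \ref{junction}(a) gives $\beta_1$, with norm bounded independently of $\sigma$ and $\tau$, such that $g:=e+\cL_J\beta_1$ vanishes for $r\le\sigma/8$ on the junctions. We have $\|(\cL_0-\cL_J)\beta_1\|=O(\sigma)+o(1)$ as $\tau\to0$.

Now $g$ is a form on $X$ with integral zero, and \eqref{onto} cancels it by a closed form on $X$. Carry that form to the new Lagrangian by flattening its local primitives, as in Lemma \ref{transplant}. The error is $o(1)$.

Fix $\sigma$ small. By iteration, $\cL_0$ has a right inverse on forms of integral zero, bounded independently of $\tau$. The contraction principle gives a solution with $\|\alpha\|=O(\tau^3)$. Then $|\alpha|_1/r=O(\tau^{1/2})$, so the solution is embedded.
\end{proof}

\section{Examples}\label{ex}
It remains to find formal fillings. We map $W$ into a tree in $M$ through the $p_i$, and trivialize $(TM,\omega,\Omega/\psi)$ along it. The condition on $[\omega]$ is then automatic. Once $W$ has a metric and an orientation, we need only extend from $\partial W$ a section of a bundle with fibre $SU(n)$.

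\begin{proof}[Proof of Theorem {\rm B}]
Let $W$ be a union of handlebodies bounding the components of the links. Since $SU(3)$ is $2$-connected, the section extends. Now apply Theorem \ref{embedded}.
\end{proof}

In particular every smooth quintic $3$-fold, with its Ricci-flat metric, contains an embedded compact special Lagrangian with exactly one singular point. The point can be chosen at will, and so can the cone, up to a small change of phase.

\begin{proof}[Proof of Corollary {\rm C}]
(i) The Harvey--Lawson cone is given by $|z_1|=\dots=|z_n|$ and $\arg(z_1\cdots z_n)=(n+1)\pi/2$. Its link is an orbit of the maximal torus of $SU(n)$. Take $W=D^2\times T^{n-2}$ for each cone. In the product trivialization of $TW$, the boundary section $T^{n-1}\to SU(n)$ is a pointwise product of maps which factor through circles. Since $SU(n)$ is simply connected, it is null-homotopic and extends.

(ii) Let $C$ have link $\Sigma$. The immersion $(t,x)\mapsto(t+i)^{1/n}x$ of $\R\times\Sigma$ is special Lagrangian, with ends asymptotic to $C$ and $e^{i\pi/n}C$; see \cite{HP}. Its tangent map gives a formal filling of these two cones, with $W=[0,1]\times\Sigma$.

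(iii) The cone in question is that over $\{AA^{\mathsf T}:A\in SU(3)\}\subset\operatorname{Sym}^2\C^3$. Its link has Stiefel--Whitney number $w_2w_3\ne0$ \cite{HP}. So an odd number of copies does not bound, and has no formal filling. An even number occurs by the fillings in (ii).
\end{proof}

\end{document}
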